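\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\KK}{\mathbb K}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\p}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\OO}{\mathcal O}
\newcommand{\NN}{\mathcal N}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fw}{\mathfrak w}
\newcommand{\fz}{\mathfrak z}
\DeclareMathOperator{\ad}{ad}
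\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\End}{End}

\begin{document}

\title{The ascending chain condition for two-sided ideals in enveloping algebras of Lie superalgebras of vector fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the conjecture of Petukhov and Sierra that two-sided ideals in the enveloping algebra of the positive Witt algebra satisfy the ascending chain condition. We prove the same for the Witt and Virasoro algebras, for vector fields on an affine space or a torus of any dimension, and for superconformal algebras, including $E(1,6)$.
\end{abstract}

\section{Introduction}

Enveloping algebras of Lie algebras of vector fields have a great many one-sided ideals, but rather few two-sided ones.

Sierra and Walton \cite{SW} showed that the enveloping algebra of the positive Witt algebra $W_+=t^2\CC[t]\frac{d}{dt}$ is not Noetherian, and neither are those of the Witt and Virasoro algebras. This is now known for every infinite-dimensional Lie algebra of vector fields on an affine curve \cite{BI}.

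On the other hand, Petukhov and Sierra \cite{PS1} conjectured that two-sided ideals of $U(W_+)$ satisfy the ascending chain condition. They proved it for ideals generated by quadratic elements, and proved its analogue for radical Poisson ideals of the symmetric algebra $S(W_+)$. Iyudu and Sierra \cite{IS} showed that proper quotients of $U(W_+)$ have finite Gelfand--Kirillov dimension, which gives the chain condition for completely prime ideals. Le\'on S\'anchez and Sierra \cite{LS} extended the result on radical Poisson ideals to the Virasoro algebra and to all simple graded Lie algebras of polynomial growth. As far as we know, the case of arbitrary ideals has remained open, even for $W_+$.

One step of our proof uses the representation theory of Lie conformal superalgebras, as developed in \cite{CK} and carried out for $CK_6$ by Boyallian, Kac and Liberati \cite{BKL}. That theory rests on two principles. First, a conformal module should be studied as a module over the annihilation superalgebra. Second, non-degenerate modules should be separated from degenerate ones, and the latter placed in a complex of de~Rham type.

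In the present paper we apply the first principle at each point of a moving configuration, and prove the conjecture. The result (Theorem \ref{main}) concerns all Poisson ideals of the symmetric algebra and all two-sided ideals of the enveloping algebra. It covers the Witt and Virasoro algebras, polynomial vector fields on $\CC^n$ and on $(\CC^\times)^n$, and the Lie superalgebras attached to $W_N$, $S_{N,0}$, $K_N$, $K_4'$ and $CK_6$.

The proof has two parts. The first principle shows that, up to the center, a non-zero Poisson ideal contains all expressions of some degree $k$ that vanish to high order when two of their $k$ arguments collide. The quotient by these expressions is built from finitely many modules, each depending on finitely many moving points. We then show that these modules are Noetherian (Theorem \ref{finite}); the treatment of the degenerate case resembles the second principle.

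Several ingredients are borrowed. That tensor products of modules of tensor fields are Noetherian is due to Feigin and Fuchs \cite{FF} for the line, and to Feigin, Kanel-Belov and Khoroshkin \cite{FKK} in higher dimension. Formula (\ref{diff}) is an instance of the differentiators of Billig and Futorny \cite{BF}. That proper ideals are governed by distributions with finite support was discovered in \cite{PS2}, and used in \cite{Ph} to construct primitive ideals. The determinants in Lemma \ref{active} are the classical Hankel determinants.

The plan is the following. Section \ref{s2} recalls Lie conformal superalgebras and describes the class that we consider. Section \ref{s3} introduces the modules with finite support. In Section \ref{s4} we state the two theorems and prove them by a sequence of lemmas. One computation is deferred to Appendix \ref{app}.

\section{Lie conformal superalgebras and their annihilation superalgebras}\label{s2}

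The base field is $\CC$. Subalgebras and ideals of superalgebras are $\ZZ/2\ZZ$-graded unless we say otherwise. We fix $n\ge1$, write $\p=(\p_1,\dots,\p_n)$ and $\la=(\la_1,\dots,\la_n)$, and use multi-indices $\alpha\in\ZZ_+^n$. For details see \cite{K,BDK}.

\begin{definition}
A \emph{Lie conformal superalgebra} in $n$ variables is a $\ZZ/2\ZZ$-graded $\CC[\p]$-module $R$ with an even bilinear operation $[a_\la b]=\sum_\alpha\frac{\la^\alpha}{\alpha!}a_{(\alpha)}b\in\CC[\la]\otimes R$ such that
\begin{gather*}
[\p_ja_\la b]=-\la_j[a_\la b],\qquad [a_\la b]=-(-1)^{p(a)p(b)}[b_{-\la-\p}\,a],\\
[a_\la[b_\mu c]]=[[a_\la b]_{\la+\mu}c]+(-1)^{p(a)p(b)}[b_\mu[a_\la c]].
\end{gather*}
It is \emph{simple} if it is not abelian and has no ideals other than $0$ and $R$.
\end{definition}

Throughout, $A_1$ is either $\CC[s]$ or $\CC[s,s^{-1}]$, and $A=A_1^{\otimes n}$, with variables $t_1,\dots,t_n$. The space
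\[
\fg=(R\otimes A)\Big/\sum_j\Big(\p_j+\frac{\p}{\p t_j}\Big)(R\otimes A)
\]
is a Lie superalgebra with the bracket
\begin{equation}\label{br}
[af,bg]=\sum_\alpha (a_{(\alpha)}b)\,\frac{f^{(\alpha)}}{\alpha!}\,g .
\end{equation}
For $A_1=\CC[s]$ it is the \emph{annihilation superalgebra} of $R$.

\begin{definition}
We call $R$ \emph{framed} if $R=\CC[\p]\otimes V$, where $V$ has a finite homogeneous basis $a_1,\dots,a_r$ and contains non-zero even elements $L_1,\dots,L_n$ with the following properties.

(F1) $[{L_j}_\la L_j]=(\p_j+2\la_j)L_j$, and $(L_j)_{(0)}=\p_j$ on $R$.

(F2) There are numbers $\mu_{ij}$ such that, after setting $\la_k=0$ for $k\ne j$,
\[
[{L_j}_\la a_i]\equiv\big(\p_j+(1-\mu_{ij})\la_j\big)a_i \mod \sum_{i'<i}\CC[\la,\p]\,a_{i'} .
\]
In this case $\fg=V\otimes A$. A subalgebra of $\fg$ is \emph{open} if it contains $V\otimes\fq$ for some ideal $\fq\subset A$ of finite codimension.
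\end{definition}

There are two families of simple framed examples.

Let $n=1$, and let $R$ be finite and simple, with a Virasoro element $L$ such that $L_{(0)}=\p$ and $L_{(1)}$ is diagonalizable. Then $R$ is free, since its torsion is central. Take for $V$ an $L_{(1)}$-invariant graded complement to $\p R$ containing $L$, and order an eigenbasis by the real parts of the eigenvalues. Then (F2) holds, because $L_{(k)}$ lowers eigenvalues by $k-1$. This applies to $W_N$, $S_{N,0}$, $K_N$ $(N\ne4)$, $K'_4$ and $CK_6$, see \cite{FK}. For $R=K_0$ and $A_1=\CC[s]$, the algebra $W_+$ is open in $\fg$. The annihilation superalgebra of $CK_6$ is the polynomial form of $E(1,6)$.

For any $n$, let $R$ be free on $L_1,\dots,L_n$, with $[{L_j}_\la L_k]=(\p_j+\la_j)L_k+\la_kL_j$. It is framed, and it is simple \cite{BDK}. The map $L_jg\mapsto-g\,\p/\p t_j$ identifies $\fg$ with the Lie algebra of all derivations of $A$.

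\begin{proposition}\label{dense}
Let $R$ be simple and framed.

(a) The operators $a_{(\alpha)}$, $a\in V$, generate a dense subalgebra of $\End_\CC R$.

(b) The center $\fz$ of $\fg$ is finite-dimensional.
\end{proposition}

\begin{proof}
(a) By (F1), a graded invariant subspace is an ideal. Hence $R$ is an irreducible supermodule, of countable dimension. By Schur's lemma and the density theorem for supermodules, it suffices to exclude an invertible odd operator $\theta$ that supercommutes with all $a_{(\alpha)}$. Such a $\theta$ commutes with $\p$, and skew-symmetry gives $[\theta a_\la b]=\theta[a_\la b]$. So the odd element $G=\theta L_1$ satisfies $[G_\la G]=(\p_1+2\la_1)\theta^2L_1$. But $[G_\la G]=[G_{-\la-\p}G]$, whence $\theta^2L_1=0$, a contradiction.

(b) The element $-L_j1$ acts on $V\otimes A$ as $\p/\p t_j$. Hence $\fz\subset V\otimes1$.
\end{proof}

\section{Tensor modules and modules with finite support}\label{s3}

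Fix a monic polynomial $q\in\CC[s]$, with $q(0)\ne0$ in the Laurent case, and put $\fq=(q(t_1),\dots,q(t_n))\subset A$. Every ideal of finite codimension contains an ideal of this form. Let $\fw$ be the Lie algebra spanned by the vector fields
\begin{equation}\label{xi}
\xi=f(t_j)\frac{\p}{\p t_j},\qquad f\in qA_1,\quad 1\le j\le n .
\end{equation}
The letters $\xi$, $f$, $j$ will be related in this way below. We call $j$ the \emph{direction} of $\xi$.

For $\nu\in\CC$ let $F_\nu$ be the space $A_1$, on which $f\frac{d}{ds}$ acts by $\rho_\nu(f)=f\frac d{ds}+\nu f'$. The degenerate modules are $F_0$ and $F_1$. They form the de~Rham complex
\begin{equation}\label{deRham}
\tfrac{d}{ds}\colon F_0\to F_1,
\end{equation}
whose kernel and cokernel are trivial modules of dimension at most $1$. Note that $\rho_1(f)=\frac d{ds}\circ f$.

The non-degenerate modules are distinguished as follows. The operator $\rho_\nu(f)\rho_\nu(g)$ equals $\nu fg''+\nu^2f'g'$ plus terms containing at most one derivative of $f$ and $g$. Hence the linear map $f(s)g(s')\mapsto\rho_\nu(f)\rho_\nu(g)$ sends
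\begin{equation}\label{diff}
(s'-s)^2\phi(s,s')\ \longmapsto\ \text{multiplication by }\ 2\nu(1-\nu)\,\phi(s,s).
\end{equation}

Let $E=\bigoplus_{i=1}^ry_i(A)$ be a direct sum of copies of $A$, each even or odd, on which $\fw$ acts by
\[
\xi\,y_i(g)=y_i\Big(f(t_j)\frac{\p g}{\p t_j}+\mu_{ij}f'(t_j)g\Big),\qquad \mu_{ij}\in\CC .
\]
From now on a \emph{module} is a module over $S(E)\rtimes U(\fw)$. An ideal is \emph{stable} if it is preserved by $\fw$. Adding scalars to the operators $\xi$ does not change the lattice of submodules, so we shall ignore such scalars.

The link with Section \ref{s2} is the following. Filter $S(\fg)$ by giving $a_ig$ the degree $i$, and let $\xi$ act by $-\ad(L_jf(t_j))$. By (\ref{br}) and (F2),
\begin{equation}\label{gr}
\operatorname{gr}S(\fg)=S(E),\qquad a_ig\mapsto y_i(g),
\end{equation}
as algebras with an action of $\fw$.

Let $J=J_1\sqcup\dots\sqcup J_n$ be a finite set, and let $\OO=A_1^{\otimes J}$, with variables $z_a$, $a\in J$. Let $\xi$ act on $\OO$ by $\sum_{a\in J_j}f(z_a)\,\p/\p z_a$. Extend $y_i$ to an $\OO$-linear map $\OO\otimes A\to\OO\otimes S(E)$. For $m\ge1$ put
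\[
h_j=\Big(q(t_j)\prod_{a\in J_j}(t_j-z_a)\Big)^m,
\]
and let $T=T_{J,m}$ be the quotient of $\OO\otimes S(E)$ by the ideal generated by all $y_i(h_jg)$, $g\in\OO\otimes A$. This ideal is stable, because $t_j-z_a$ divides $f(t_j)-f(z_a)$ and $q$ divides $f$.

The $\OO$-module $(\OO\otimes A)/(h_1,\dots,h_n)$ is free of finite rank. So $T$ is a free supercommutative $\OO$-algebra on finitely many generators. In particular it is a Noetherian ring and a free $\OO$-module.

For $\nu\in\CC^J$ let $T(\nu)$ be the space $T$, on which $S(E)$ acts by multiplication and $\xi$ acts by
\[
\xi+\sum_{a\in J_j}\nu_af'(z_a).
\]
We use the same notation for quotients of stable ideals of $T$.

Let $\Delta$ be the product of all $q(z_a)$ and of all differences $z_a-z_b$, taken over unordered pairs $\{a,b\}$ lying in the same $J_j$. Let $X_j$ consist of the $z_a$, $a\in J_j$, and the roots of $q$. Elements $x\in X_1\times\dots\times X_n$ are called \emph{sites}. By the Chinese remainder theorem,
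\begin{equation}\label{loc}
T[\Delta^{-1}]=\OO[\Delta^{-1}]\otimes Q,\qquad y_i(g)=\sum_{x,\alpha}\frac{g^{(\alpha)}(x)}{\alpha!}\,y_{i,x,\alpha},
\end{equation}
where $Q$ is a free supercommutative algebra on finitely many elements $y_{i,x,\alpha}$. Applying $\xi$ to $(t-x)^\alpha$, we find
\begin{equation}\label{act}
\xi=\sum_{a\in J_j}f(z_a)\frac{\p}{\p z_a}+\sum_{w\in X_j}\sum_{k\ge0}f^{(k+1)}(w)\,e_{j,w,k}.
\end{equation}
Here $e_{j,w,k}$ is the derivation of $Q$ given by
\[
e_{j,w,k}\,y_{i,x,\alpha}=\delta_{w,x_j}\Big(\frac{\alpha_j}{(k+1)!}+\frac{\mu_{ij}}{k!}\Big)y_{i,x,\alpha+k\epsilon_j},
\]
where $\epsilon_j$ is the $j$-th unit vector and symbols that are not among the generators are zero. Let $\fb$ be the Lie algebra generated by the $e_{j,z_a,k}$ and by the parts of the sums (\ref{act}) in which $w$ is a root of $q$.

\begin{proposition}\label{stable}
Let $\fa$ be a stable ideal of $T$.

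(a) We have $\fa[\Delta^{-1}]=\OO[\Delta^{-1}]\otimes I$ for a $\fb$-invariant ideal $I$ of $Q$.

(b) Every non-zero $\fb$-invariant ideal of $Q/I$ contains an even or odd element $v\ne0$ such that
\[
\xi v=\Big(\sum_{a\in J_j}\nu'_af'(z_a)+\chi(\xi)\Big)v
\]
for all $\xi$, with some $\nu'\in\CC^J$ and scalars $\chi(\xi)$.
\end{proposition}

\begin{proof}
(a) The ideal $\fa[\Delta^{-1}]$ is preserved by (\ref{act}) also when $f$ has coefficients in $\OO[\Delta^{-1}]$. By Hermite interpolation, such an $f$ can have arbitrary jets at the $z_a$ and vanish to high order at the roots of $q$. So the ideal is preserved by each $\p/\p z_a$ and each $e_{j,z_a,k}$, and then by $\fb$. Finally, $\OO[\Delta^{-1}]$ is a simple module over its ring of differential operators, with only scalar endomorphisms.

(b) The Lie algebra $\fb$ acts triangularly on the generators of $Q$, and the $e_{j,w,k}$ with $k\ge1$ act on them nilpotently. Apply Lie's theorem to the elements of bounded degree and given parity in the ideal.
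\end{proof}

\section{Ascending chains}\label{s4}

The first theorem is the technical heart of the paper.

\begin{theorem}\label{finite}
For all $E$, $q$, $J$, $m$ and $\nu$, the module $T_{J,m}(\nu)$ is Noetherian.
\end{theorem}

From it we shall deduce our main result.

\begin{theorem}\label{main}
Let $R$ be a simple framed Lie conformal superalgebra. Let $\fk$ be an open subalgebra of $\fg$, or a central extension of one by a finite-dimensional superspace. Then the ascending chain condition holds for

(a) Poisson ideals of $S(\fk)$;

(b) two-sided ideals of $U(\fk)$, whether $\ZZ/2\ZZ$-graded or not.
\end{theorem}

\begin{remark}
(a) The case $\fk=W_+$ is the conjecture of \cite{PS1}. The theorem also applies to the Witt, Virasoro and Neveu--Schwarz algebras, to $E(1,6)$, to vector fields on $\CC^n$ and $(\CC^\times)^n$, and to their subalgebras of fields vanishing to given orders at finitely many points.

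(b) It follows in the usual way that every two-sided ideal of $U(\fk)$ is finitely generated and has finitely many minimal primes, and that every surjective endomorphism of $U(\fk)$ is injective.

(c) For $E=0$ and $A_1=\CC[s]$, Theorem \ref{finite} is a statement about tensor products of the modules $F_\nu$, as in \cite{FF,FKK}. We do not use those results.

(d) The frame cannot be dropped. Let $\mathfrak s$ be a simple finite-dimensional Lie algebra. The surjection $S^2(\mathfrak s[t])\to\CC[t]$, $af\cdot bg\mapsto(a|b)fg$, is invariant. So the preimage of any subspace of $\CC[t]$, together with $S^{\ge3}(\mathfrak s[t])$, is a Poisson ideal, and the chain condition fails.

(e) The theorem does not cover divergence-free, Hamiltonian or contact vector fields in more than one even variable.
\end{remark}

We first prove Theorem \ref{finite}, by induction on $|J|$. If $J=\emptyset$, then $T$ is a Noetherian ring and a quotient of $S(E)$, so there is nothing to prove. In Lemmas \ref{torsion}--\ref{chain} we assume the theorem for smaller sets $J$.

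\begin{lemma}\label{torsion}
Let $\fa\subset\fa'$ be stable ideals of $T$ with $\Delta^k\fa'\subset\fa$ for some $k$. Then $(\fa'/\fa)(\nu)$ is Noetherian.
\end{lemma}

\begin{proof}
Each linear factor $\ell$ of $\Delta$ generates a stable ideal. Consider the module $(\ell^{l}T/\ell^{l+1}T)(\nu)$.

If $\ell=z_a-z_b$, it is a quotient of $T_{J\setminus\{b\},2m}(\nu')$, where $\nu'_a=\nu_a+\nu_b+l$ and the other entries are unchanged. If $\ell=z_a-c$ with $q(c)=0$, it is a quotient of $T_{J\setminus\{a\},2m}(\nu)$, up to the scalars $(\nu_a+l)f'(c)$. In both cases it is Noetherian.

As $T$ is free over $\OO$, the module $(T/\Delta^{l}T)(\nu)$ embeds in a finite direct sum of modules $(T/\ell^{l'}T)(\nu)$. So it is Noetherian for every $l$. By the Artin--Rees lemma, $\fa'\cap\Delta^lT\subset\Delta^k\fa'\subset\fa$ for large $l$. Thus $\fa'/\fa$ is a subquotient of $T/\Delta^lT$.
\end{proof}

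Suppose that Theorem \ref{finite} fails for $T$. Choose $\fa$ maximal among the stable ideals for which $(T/\fa)(\nu)$ is not Noetherian for some $\nu$. Put $\bar T=T/\fa$, and let $I$ be as in Proposition \ref{stable}. By the choice of $\fa$,
\begin{equation}\label{max}
\begin{gathered}
(\bar T/\fa')(\nu)\text{ is Noetherian for every $\nu$}\\
\text{and every non-zero stable ideal }\fa'\subset\bar T.
\end{gathered}
\end{equation}

\begin{lemma}\label{prime}
The algebra $\bar T$ embeds in $\OO[\Delta^{-1}]\otimes Q/I$, and $Q/I$ is a purely even integral domain.
\end{lemma}

\begin{proof}
The $\Delta$-torsion of $\bar T$ is a stable ideal. It is a Noetherian submodule of every $\bar T(\nu)$ by Lemma \ref{torsion}, so it vanishes by (\ref{max}). This gives the embedding.

Suppose that the second claim fails. Then $Q/I$ has a non-zero ideal consisting of zero divisors: the nilradical or, if that is zero, a minimal prime. In characteristic zero these ideals are preserved by even derivations. Take $v$ in this ideal as in Proposition \ref{stable}(b), and choose $k$ with $v_1=\Delta^kv\in\bar T$.

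The ideal $\bar Tv_1$ and the annihilator $\fa'$ of $v_1$ are non-zero stable ideals of $\bar T$. Multiplication by $v$ maps the submodule $\Delta^k(\bar T/\fa')$ of $(\bar T/\fa')(\nu+\nu')$ onto the submodule $\bar Tv_1$ of $\bar T(\nu)$. It is a morphism, up to the scalars $\chi(\xi)$. By (\ref{max}), both $\bar Tv_1$ and $\bar T/\bar Tv_1$ are Noetherian for every $\nu$. This contradicts the choice of $\fa$.
\end{proof}

Call $a\in J_j$ \emph{passive} if $y_{i,x,\alpha}=0$ in $Q/I$ for all $i$, all $\alpha$ and all sites with $x_j=z_a$. Otherwise call it \emph{active}. Write $\OO=\OO'\otimes\OO''$, where $\OO'$ involves the active variables and $\OO''$ the passive ones. Let $Y$ be the image of $S(E)$ in $\bar T$. By (\ref{loc}) and (\ref{act}),
\begin{equation}\label{split}
\bar T(\nu)=(\OO'Y)(\nu)\otimes\bigotimes_{a\text{ passive}}F_{\nu_a}.
\end{equation}
Here $S(E)$ acts on the first factor only, and $\xi$ acts on the factor $F_{\nu_a}$ only if $a\in J_j$. If the factor belonging to a passive index $a$ is deleted, what remains is a quotient of $T_{J\setminus\{a\},m}(\nu)$, hence is Noetherian.

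Fix $\nu$ such that $\bar T(\nu)$ is not Noetherian. If $\nu_a=0$ for a passive $a$, then by (\ref{deRham}) the module with $\nu_a$ replaced by $1$ is not Noetherian either. So we may assume that $\nu_a\ne0$ for all passive $a$.

Let $D$ be the set of passive $a$ with $\nu_a=1$. Let $\tilde\nu$ be $\nu$ with these entries replaced by $0$, and put
\[
d=\prod_{a\in D}\frac{\p}{\p z_a}\colon\ \bar T(\tilde\nu)\longrightarrow\bar T(\nu).
\]
This is a morphism of modules. By (\ref{deRham}), its cokernel embeds in a finite direct sum of modules with one passive factor deleted. Consequently,
\begin{equation}\label{bad}
\text{the submodule $d\bar T$ of $\bar T(\nu)$ is not Noetherian.}
\end{equation}
We shall contradict this by showing that the module operators come close to multiplying by all functions of the $z_a$.

\begin{lemma}\label{active}
There exist a $\fw$-invariant subalgebra $\La'\subset\OO'$ and a non-zero $u'\in Y$ such that $u'\La'\subset Y$ and $\OO'$ is finite over $\La'$. Moreover, for each $j$ there is a monic $H_j\in\La'[s]$ which vanishes at the active $z_a$, $a\in J_j$, and at no passive one.
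\end{lemma}

\begin{proof}
Let $\KK$ be the fraction field of $\bar T$, and view $y_i$ as a $\KK$-linear functional on $\KK\otimes A$. Let $C_i$ be the quotient of $\KK\otimes A$ by the largest ideal on which $y_i$ vanishes. By (\ref{loc}), $C_i$ is finite-dimensional, and it is supported exactly at the sites $x$ for which some $y_{i,x,\alpha}$ is non-zero. The form $y_i(gg')$ is non-degenerate on $C_i$.

Choose elements $g_k\in A$ that form a basis of $C_i$. For $\phi\in A$ put
\[
\delta_i(\phi)=\det\big(y_i(\phi g_kg_l)\big)_{k,l}\in Y .
\]
Then $\delta_i(1)\ne0$ and $\delta_i(\phi)=\Nm_i(\phi)\,\delta_i(1)$, where
\[
\Nm_i(\phi)=\det(\phi|_{C_i})=\prod_x\phi(x)^{\dim C_{i,x}}\in\OO'
\]
and $C_{i,x}$ is the local factor of $C_i$ at $x$.

Let $\La'$ be the span of all products $\prod_i\Nm_i(\phi_i)$, $\phi_i\in A$, and let $u'=\prod_i\delta_i(1)$. Since norms are multiplicative, $\La'$ is an algebra, and $u'\La'\subset Y$. It is $\fw$-invariant, because $\xi\Nm_i(\phi)$ is the coefficient of $\varepsilon$ in the polynomial $\Nm_i(\phi+\varepsilon\,\xi\phi)$.

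The polynomials $H_j(s)=\prod_i\Nm_i(s-t_j)$ have the required properties, and they show that the active $z_a$ are integral over $\La'$. In the Laurent case the polynomials $\prod_i\Nm_i(s-t_j^{-1})$ do the same for the $z_a^{-1}$.
\end{proof}

Let $G$ be the group of permutations of the passive indices that preserve $D$ and each $J_j$. Put
\[
\La''=(\OO'')^G,\qquad Z=\La'\La''Y\subset\bar T .
\]
The subalgebra $Z$ is $\fw$-invariant, and $\bar T=\OO Y$ is a finite $Z$-module. By the Artin--Tate lemma, $Z$ is a Noetherian ring. Let $B$ be the image of $S(E)\rtimes U(\fw)$ in $\End_\CC\bar T(\nu)$.

\begin{lemma}\label{conductor}
There is a non-zero $u\in Z$ such that $d\circ uz\in B$ for all $z\in Z$.
\end{lemma}

The proof is a computation based on (\ref{diff}), and is given in Appendix \ref{app}.

\begin{lemma}\label{chain}
The submodule $d\bar T$ of $\bar T(\nu)$ is Noetherian.
\end{lemma}

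\begin{proof}
Let $M_1\subset M_2\subset\cdots$ be submodules of $d\bar T$. The $Z$-modules $ZM_i$ stabilize, and after dropping some terms we may assume that they all equal $M=ZM_1$. Put
\[
M^-=\{v\in M\mid d(Zv)\subset M_1\},\qquad M^+=\bar T\cap\KK_ZM,
\]
where $\KK_Z\subset\KK$ is the fraction field of $Z$.

Since $Z$ is $\fw$-invariant, $M$ and $M^+$ are submodules of $\bar T(\nu)$. They are also submodules of $\bar T(\tilde\nu)$, because the two actions of $\xi$ differ by $\sum_{a\in D\cap J_j}f'(z_a)\in Z$. The space $M^-$ is the largest $Z$-submodule of the submodule $M\cap d^{-1}(M_1)$ of $\bar T(\tilde\nu)$. So it is a submodule of $\bar T(\tilde\nu)$ as well. By Lemma \ref{conductor}, $uM\subset M^-$.

Hence $M^+/M^-$ is a finitely generated torsion $Z$-module. Its annihilator $\fe\subset Z$ is non-zero and $\fw$-invariant. By the Artin--Rees lemma, $M^+\cap\fe^l\bar T\subset\fe M^+\subset M^-$ for large $l$. Thus $M^+/M^-$ is a subquotient of $(\bar T/\fe^l\bar T)(\tilde\nu)$, and it is Noetherian by (\ref{max}).

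We claim that $M^+\cap d\bar T\subset dM^+$. All our operators are differential operators on the domain $\bar T$, so they extend uniquely to $\KK$, with the same relations. The space $\KK_ZM$ is preserved by $B$ and by $u^{-1}$, hence by $d=(d\circ u)\circ u^{-1}$. It follows that $M^+$ is preserved by
\[
\Theta=d\circ\prod_{a\in D}z_a .
\]
By (\ref{split}), $\Theta$ is diagonalizable on $\bar T$. Also $\Theta\bar T=d\bar T$: both operators are surjective if $A_1=\CC[s]$, and otherwise the $z_a$ are invertible. Therefore $M^+\cap d\bar T=\Theta M^+\subset dM^+$, as claimed.

We have shown that $dM^-\subset M_i\subset dM^+$ for all $i$. The module $dM^+/dM^-$ is a quotient of $M^+/M^-$, so the chain stabilizes.
\end{proof}

Lemma \ref{chain} contradicts (\ref{bad}). This proves Theorem \ref{finite}.

\medskip

We turn to Theorem \ref{main}. View $A^{\otimes k}$ as the ring of functions of $k$ points $z_1,\dots,z_k$, where $z_b=(z_{b1},\dots,z_{bn})$. Let $\fd_k\subset A^{\otimes k}$ be the product of the ideals of the diagonals $z_b=z_{b'}$, $b<b'$, and of the ideals generated by $\fq$ in each of the $k$ tensor factors. It is $\fw$-invariant. For a word $\mathbf i=(i_1,\dots,i_k)$ put
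\[
\pi_{\mathbf i}(g_1\otimes\dots\otimes g_k)=y_{i_1}(g_1)\cdots y_{i_k}(g_k).
\]
Let $I_{k,l}$ be the stable ideal of $S(E)$ generated by all $\pi_{\mathbf i}(\fd_k^l)$. We use the same symbol for the ideal of $S(\fg)$ obtained by writing $a_ig$ for $y_i(g)$.

\begin{lemma}\label{layers}
The module $S(E)/I_{k,l}$ is Noetherian for all $k\ge0$ and $l\ge1$.
\end{lemma}

\begin{proof}
We have $S(E)=I_{0,l}\supset I_{1,l}\supset\cdots$, so it suffices to treat $I_{k,l}/I_{k+1,l}$. Take $J_j=\{(b,j)\mid 1\le b\le k\}$ and $m=l$, so that $\OO=A^{\otimes k}$. For a word $\mathbf i$ put $\nu_{(b,j)}=\mu_{i_bj}$.

The map $\Phi\otimes v\mapsto v\,\pi_{\mathbf i}(\Phi)$ is a morphism from $\fd_k^l\otimes S(E)$, with the action twisted by $\nu$, to $I_{k,l}/I_{k+1,l}$. The images of these finitely many maps span the target. Since $\fd_k^l\,h_j\subset\fd_{k+1}^l$, each map factors through $\fd_k^l\otimes_\OO T$. As $T$ is free over $\OO$, this is a submodule of $T(\nu)$, and Theorem \ref{finite} applies.
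\end{proof}

\begin{lemma}\label{just}
Let $R$ be simple and framed. Let $I\subset S(\fg)$ be an ideal which is homogeneous for the usual degree, is preserved by $\ad(V\otimes\fq)$, and is not contained in $\fz S(\fg)$. Then $I\supset I_{k,l}$ for some $k$ and $l$.
\end{lemma}

\begin{proof}
Choose an even or odd element of $I\cap S^k(\fg)$ outside $\fz S(\fg)$. We may assume that $k\ge1$. Write it as $\pi(v)$, where $\pi\colon\fg^{\otimes k}\to S^k(\fg)$ is the projection and $v$ is a supersymmetric tensor.

Put $\OO=A^{\otimes k}$, and denote by a bar the projection $R^{\otimes k}\otimes\OO\to\fg^{\otimes k}=V^{\otimes k}\otimes\OO$. Consider the $\OO$-module
\[
\NN=\{\eta\in R^{\otimes k}\otimes\OO\mid \pi(\overline{\eta\Phi})\in I\text{ for all }\Phi\in\OO\}.
\]

We first show that $\NN\ne0$. For $b_1,\dots,b_k\in V$ and $\Phi=g_1\otimes\dots\otimes g_k$ put
\begin{align*}
P(\Phi)&=\big(\ad(b_1g_1)\otimes\dots\otimes\ad(b_kg_k)\big)v,\\
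P'(\Phi)&=\ad(b_1g_1)\cdots\ad(b_kg_k)\,v ,
\end{align*}
and extend by linearity. The image of $v$ in $(\fg/\fz)^{\otimes k}$ is non-zero, so we can choose homogeneous $b_1,\dots,b_k$ with $P\ne0$. By (\ref{br}), $P$ is a differential operator $\OO\to V^{\otimes k}\otimes\OO$. Hence $P(\Phi)=\overline{\eta\Phi}$ for some $\eta\ne0$.

Expand $P'(\Phi)$ by the Leibniz rule. A term in which two operators act on the same tensor factor involves only derivatives of $\Phi$ of bounded order, restricted to a diagonal. So it vanishes for $\Phi\in\fd_k^l$, if $l$ is large. By the supersymmetry of $v$, each of the remaining $k!$ terms has image $\pi P(\Phi)$ in $S^k(\fg)$. Since $\fd_k^l\subset\fq^{\otimes k}$, we have $\pi P'(\Phi)\in I$. Thus $\eta\,\fd_k^l\subset\NN$.

Next we find operators preserving $\NN$. A superscript $[b]$ will indicate the action on the $b$-th factor of $R^{\otimes k}$. By (\ref{br}), the action of $ag$ on $\fg^{\otimes k}$ lifts to the $\OO$-linear operator
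\[
\sum_{b=1}^k\sum_\alpha\frac{g^{(\alpha)}(z_b)}{\alpha!}\,a^{[b]}_{(\alpha)} .
\]
For $a\in V$ and $g\in\fq$ this operator preserves $\NN$. So does $\p_j^{[b]}+\p/\p z_{bj}$, because its image is killed by the projection.

Let $x$ be a closed point outside the zero set of $\fd_k$, with local ring $\OO_x$. By the Chinese remainder theorem, an element $g\in\OO_x\otimes\fq$ can have arbitrary jets of any given order at $z_1,\dots,z_k$. Each element of $R$ is killed by almost all $a_{(\alpha)}$. Hence $\NN_x$ is preserved by every $a^{[b]}_{(\alpha)}$ separately: it is a module over $k$ copies of the annihilation superalgebra.

By Proposition \ref{dense}(a), $\NN_x=R^{\otimes k}\otimes\fa_x$ for an ideal $\fa_x\subset\OO_x$, which is non-zero since $\NN$ is torsion-free. This ideal is preserved by all $\p/\p z_{bj}$, so $\fa_x=\OO_x$.

Therefore $(R^{\otimes k}\otimes\OO)/\NN$ is supported on the zero set of $\fd_k$. As $V$ is finite-dimensional, $V^{\otimes k}\otimes\fd_k^{l}\subset\NN$ for some $l$. This means that $I\supset I_{k,l}$.
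\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We use repeatedly that, for an increasing filtration indexed by $\ZZ_+$, two nested ideals with the same associated graded ideal coincide.

Consider first a chain of ideals of $S(\fg)$ that contain $\fz$ and are preserved by $\ad(V\otimes\fq)$. Passing to components of top degree, we may assume that they are homogeneous. If the chain is not constant, then by Lemma \ref{just} its terms eventually contain some $I_{k,l}$. Under (\ref{gr}) these terms give stable ideals of $S(E)$. Those contain $I_{k,l}$, because its generators are homogeneous for the filtration in (\ref{gr}). By Lemma \ref{layers}, the chain stabilizes.

Now let $\fk\supset V\otimes\fq$ be an open subalgebra, and let $\bar\fk$ be its image in $\fg/\fz$. The algebra $S(\fg/\fz)$ is free over $S(\bar\fk)$. So extension of ideals is injective, and it takes Poisson ideals of $S(\bar\fk)$ to ideals preserved by $\ad(V\otimes\fq)$. Hence (a) holds for $\bar\fk$.

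Property (a) passes from $\mathfrak l/\fc$ to $\mathfrak l$ whenever $\fc$ is a finite-dimensional central ideal of a Lie superalgebra $\mathfrak l$. Indeed, filter $S(\mathfrak l)$ by giving $\fc$ degree $0$ and a complement degree $1$. The associated graded algebra is $S(\mathfrak l/\fc)\otimes S(\fc)$, with $\mathfrak l$ acting on the first factor only, and Hilbert's basis theorem for modules applies. By Proposition \ref{dense}(b), this proves (a) for $\fk$, and then for its central extensions.

The PBW filtration takes $\ZZ/2\ZZ$-graded two-sided ideals of $U=U(\fk)$ to Poisson ideals of $S(\fk)$. This gives (b) for graded ideals. Finally, let $U^e$ be the even part of $U\otimes U^{\rm op}$. Every $U^e$-submodule $M$ of $U_{\bar\epsilon}$, $\bar\epsilon\in\ZZ/2\ZZ$, equals $UMU\cap U_{\bar\epsilon}$. So $U$ is a Noetherian $U^e$-module, which proves (b) for all ideals.
\end{proof}

\appendix
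\section{Proof of Lemma \ref{conductor}}\label{app}

To each passive index $a\in J_j$ attach a variable $s_a$ and, if $a\notin D$, a second variable $s_a'$. We say that these variables \emph{belong to $a$} and have direction $j$. Order all the variables, with $s_a$ before $s'_a$.

Let $\Phi$ be a product of functions from $qA_1$, one in each variable. By (\ref{xi}), each factor defines an element of $\fw$ whose direction is that of its variable. Let $\Omega(\Phi)$ be the composition of these elements, in the chosen order, acting on $\bar T(\nu)$. Extend $\Omega$ linearly to functions $\Phi$ with coefficients in $\La'$, writing the coefficients on the left. By Lemma \ref{active},
\begin{equation}\label{inB}
u'\psi\,\Omega(\Phi)\in B\qquad\text{for all }\psi\in\La'.
\end{equation}

By (\ref{act}), $\xi$ acts as a sum of operators, one for each $w\in X_j$, and the operator for $w$ depends only on a bounded jet of $f$ at $w$. Expand the composition and move all functions to the left. Then $\Omega(\Phi)$ becomes a sum over the ways of assigning a point of $X_j$ to each variable of direction $j$. Each term has the form
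\[
\sum_\beta\Phi^{(\beta)}(\text{assigned points})\,P_\beta ,
\]
where the sum is finite and the operators $P_\beta$ do not depend on $\Phi$.

Let $\Psi$ be the product of the following factors:
\begin{itemize}
\item $q(s)H_j(s)$, for each variable $s$, where $j$ is its direction;
\item $s-\tilde s$, for each unordered pair of variables of the same direction that belong to different indices.
\end{itemize}
For $\phi\in\La''$ and a large even $l$, independent of $\phi$, take
\[
\Phi=\Psi^l\,\phi\big((s_a)_a\big)\prod_{a\text{ passive},\ a\notin D}(s_a'-s_a)^2 .
\]

The factors of the first kind kill every term in which a variable is assigned to an active point or to a root of $q$. Those of the second kind kill every term in which variables belonging to different indices are assigned to the same point. In each direction there are as many passive indices as passive points. So in a surviving term, the variables belonging to $a$ are all assigned to one point $z_{\sigma(a)}$, where $\sigma$ is a permutation of the passive indices preserving each $J_j$.

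At a passive point $z_b$ the relevant part of $\xi$ is $\rho_{\nu_b}(f)$, acting on the factor $F_{\nu_b}$ of (\ref{split}). Operators at different points commute. By (\ref{diff}), an index $a\notin D$ contributes the factor $2\nu_{\sigma(a)}(1-\nu_{\sigma(a)})$ and the substitution $s_a=s_a'=z_{\sigma(a)}$. This factor vanishes if $\sigma(a)\in D$, so only the terms with $\sigma\in G$ remain. In these terms an index $a\in D$ contributes the substitution $s_a=z_{\sigma(a)}$, followed by $\p/\p z_{\sigma(a)}$, because $\rho_1(f)=\frac{d}{ds}\circ f$.

Let $u''$ be the value of $\Psi^l$ at $s_a=s_a'=z_a$. It is non-zero by Lemma \ref{active}. It is $G$-invariant because $l$ is even, and so it lies in $\La'\La''$. As $\phi$ is $G$-invariant too, all the remaining terms are equal, and
\[
\Omega(\Phi)=|G|\prod_{a\text{ passive},\ a\notin D}2\nu_a(1-\nu_a)\ \cdot\ d\circ u''\phi .
\]
The constant is non-zero, since $\nu_a\ne0,1$ for these $a$.

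Put $u=u'u''$. The elements $u'\psi$ commute with $d$, so (\ref{inB}) gives $d\circ u\psi\phi\in B$ for all $\psi\in\La'$ and $\phi\in\La''$. Multiplying on the right by $Y\subset B$, we obtain $d\circ uZ\subset B$. \qed

\end{document}
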